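\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ext}{{\textstyle\bigwedge^{2}}}

\title{Plane curve complements and their homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The complement of a plane algebraic curve has the homotopy type of a finite $2$-complex. A question posed by Libgober in 1986 asks whether this homotopy type is determined by the fundamental group and the Euler characteristic. We show that it is not.
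First, we give infinitely many affine curves whose complements share these two invariants and are pairwise non-homotopy equivalent.
We then give a pair of projective curves with the same property whose common group is abelian.
Finally, we show that the answer remains negative when the combinatorial type is fixed: there are arbitrarily large families of Galois conjugate curves whose complements have isomorphic fundamental groups and pairwise distinct homotopy types.
\end{abstract}

\maketitle

\section{Introduction}
A \textit{plane curve} is a reduced algebraic curve in $\bC^2$ or in $\bC P^2$. The study of its complement began with the presentation of the fundamental group by Zariski and van Kampen. The complement is a smooth affine surface, hence homotopy equivalent to a finite $2$-complex, and Libgober showed how to obtain such a complex from the braid monodromy \cite{lib}.

For general $2$-complexes, the fundamental group and the Euler characteristic do not determine the homotopy type. The first examples are due to Dunwoody, for the trefoil group \cite{dun}, and to Metzler, for finite abelian groups \cite{met}. Infinite families were later found by Lustig \cite{lus} and by Harlander and Jensen \cite{har-jen}. Libgober asked whether the phenomenon found by Dunwoody occurs for algebraic curves. We take the formulation from \cite{cog-eld}, where the question is posed in both the affine and the projective plane.

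\begin{question}[Libgober]\label{q:lib}
Suppose that the complements of two plane curves have isomorphic fundamental groups and equal Euler characteristics. Are they homotopy equivalent?
\end{question}

Cogolludo-Agust\'in and Elduque obtained a positive answer for a class of fiber-type curves \cite{cog-eld}. To our knowledge, no counterexample was known. Related examples come from \textit{Zariski pairs}, that is, curves with the same combinatorial type and different embeddings. There are Galois conjugate curves whose complements have non-isomorphic groups \cite{acgm}, and there are Zariski pairs whose complements are homotopy equivalent \cite{gue} or even homeomorphic \cite{art-cog}. Question \ref{q:lib} concerns the case in between.

In this paper we answer Question \ref{q:lib} negatively. Our first result treats affine curves.

\begin{theorem}\label{thm:affine}
For $i\geq 0$, let $D_i\subset\bC^2$ be the curve
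\[
(y^2-x^3)\left(x^{3i+1}y^{2i+1}-(y^2-x^3)^{2i+1}\right)=0 .
\]
Then $\bC^2\setminus D_i$ has fundamental group $\langle a,b\mid a^2=b^3\rangle\times\bZ$ and Euler characteristic $1$. These complements are pairwise non-homotopy equivalent.
\end{theorem}

The second component of $D_i$ is a thrice-punctured sphere in the complement of the cusp. Its fundamental group maps to the generating pair $(a^{2i+1},b^{3i+1})$ of the trefoil group. Berridge and Dunwoody proved that these pairs give infinitely many relation modules \cite{ber-dun}, and the families in \cite{lus,har-jen} are built from them. We follow Berridge and Dunwoody in passing to the metabelian quotient, and we give a direct argument which separates all values of $i$ and allows for the extra factor $\bZ$.

In the projective plane, even an abelian group does not suffice. Put
\[
\Theta=xyz-x^3-y^3,\qquad f_2=yz-x^2,\qquad f_3=zf_2^2-2xy^2f_2+y^5 .
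\]

\begin{theorem}\label{thm:abelian}
For $a=1,2$, consider the curve in $\bC P^2$ given by
\[
f_3\,(f_2\Theta-f_3)\,(f_2^{5+a}\Theta^{a}-f_3^{2+a})=0 .
\]
Both complements have fundamental group $\bZ^2\times\bZ/5$ and Euler characteristic $2$, but they are not homotopy equivalent.
\end{theorem}

The curves in these two theorems have different degrees. Our last result shows that fixing the degrees and the singularities does not help.

\begin{theorem}\label{thm:zariski}
Let $m\in\{5,13,34,89,\dots\}$ be a Fibonacci number of odd index. There are Galois conjugate curves $C_\xi\subset\bC P^2$, indexed by the primitive $m$-th roots of unity $\xi$ and defined over $\bQ(\xi)$, with the following properties.
\begin{enumerate}[(1)]
\item The groups $\pi_1(\bC P^2\setminus C_\xi)$ are all isomorphic.
\item The complements of $C_\xi$ and $C_\zeta$ are homotopy equivalent if and only if $\zeta=\xi^{\pm1}$.
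\end{enumerate}
\end{theorem}

Galois conjugate curves have the same combinatorial type, and their complements have the same Euler characteristic. Thus we obtain Zariski tuples of unbounded size $\varphi(m)/2$, where $\varphi$ is Euler's function, which are distinguished by the homotopy type of the complement but not by its fundamental group. Conjugate varieties with different homotopy types go back to Serre \cite{ser} and, with finite fundamental group, to Abelson \cite{abe}; the point here is that they are plane curve complements with isomorphic groups.

Tori and knot groups also appear in Sugawara's work on topological line arrangements \cite{sug}. He computes the cohomology ring of the complement by taking tori as a basis of $H_2$ and reading off cup products from the linking numbers of their two circles. He also produces infinitely many homotopy types by inserting knot groups, which changes the fundamental group. In Theorem \ref{thm:affine} the knot group is kept fixed, and only the pair of generators is changed. For Theorems \ref{thm:abelian} and \ref{thm:zariski} we make a similar computation with tori when one of the two circles has finite order $m$. The linking numbers then form a square matrix over $\bZ/m$, and its determinant remembers the integral lattice spanned by the tori. This determinant is a form of the bias invariant of Metzler and Sieradski \cite{met,sie}. The loop of order $m$ is supplied by curves of Kashiwara \cite{kas}. In Theorem \ref{thm:zariski}, a line arrangement in the $m$-fold cover prevents isomorphisms of the groups from correcting the determinant.

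All our curves are reducible, and the curves $D_i$ are not transverse to the line at infinity. We do not settle Question \ref{q:lib} within the classes of irreducible curves, of affine curves transverse at infinity, or of line arrangements, nor do we settle Suciu's recent variant for Hurwitz curves \cite[Question 11.5]{suc}.

Section \ref{sec:prelim} introduces the determinant and collects the facts we need on line arrangements and on Kashiwara's curves. In Section \ref{sec:pi2}, we compute second homotopy groups and prove Theorem \ref{thm:affine}. In Section \ref{sec:pi1}, we construct the curves $C_\xi$, compute their groups, and study the isomorphisms between these groups. Section \ref{sec:type} evaluates the determinant and proves Theorems \ref{thm:abelian} and \ref{thm:zariski}. Section \ref{sec:app} verifies the properties of Kashiwara's curves.

\vspace{3mm}

\textbf{Convention.}
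Homology has integer coefficients unless stated otherwise, and modules are left modules. We write $G'$ for the commutator subgroup of a group $G$, and $\mu_m$ for the group of $m$-th roots of unity.

\section{Preliminaries}\label{sec:prelim}

\subsection{Tori and a determinant}
For a connected space $X$, there is a natural homomorphism
\[
\kappa: H_2(X)\to H_2(H_1(X))=\ext H_1(X),
\]
which satisfies $\langle\alpha\cup\beta,\tau\rangle=(\alpha\wedge\beta)(\kappa\tau)$ for $\alpha,\beta\in H^1(X)$. It sends the class of a torus $\gamma_1\times\gamma_2$ to $[\gamma_1]\wedge[\gamma_2]$.

Suppose that $H=H_1(X)$ is finitely generated and that $\Tors H$ is cyclic of order $m$, with a chosen generator $g$. The torsion subgroup of $\ext H$ is $g\wedge H$, and $g\wedge h\mapsto h$ identifies it with $(H/\Tors H)\otimes\bZ/m$.

\begin{definition}
A \textit{marking of rank $k$} on $X$ consists of a subgroup $T\cong\bZ^k$ of $H_2(X)$ with $\kappa(T)\subset g\wedge H$, and a surjection $\varpi:H\to W\cong\bZ^k$. Define $\lambda:T\to W/mW$ by $\lambda(\tau)=\varpi(h)$, where $\kappa(\tau)=g\wedge h$. We set
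\[
\delta(X)=\det\lambda\in\bZ/m,
\]
computed with $\bZ$-bases of $T$ and $W$. It is well defined up to sign.
\end{definition}

\begin{lemma}\label{lem:det}
Let $X$ and $Y$ carry markings of rank $k$, and let $f:X\to Y$ be a homotopy equivalence with $f_*T_X=T_Y$ and $f_*\ker\varpi_X=\ker\varpi_Y$. If $f_*g_X=c\,g_Y$, then $\delta(Y)=\pm c^k\delta(X)$.
\end{lemma}

\begin{proof}
We have $f_*(g_X\wedge h)=g_Y\wedge c f_*h$, and hence $\lambda_Y f_*=c\,f_*\lambda_X$. The maps $T_X\to T_Y$ and $W_X\to W_Y$ are isomorphisms of lattices, so they have determinant $\pm1$.
\end{proof}

We compute $H_2$ with the Gysin sequence. If $E$ is a smooth closed curve in a smooth complex surface $Z$, then
\begin{equation}\label{eq:gysin}
H_1(E)\to H_2(Z\setminus E)\to H_2(Z)\to H_0(E)\to H_1(Z\setminus E)
\end{equation}
is exact. The first map sends a loop to the torus of meridians over it, and the last map sends a point to its meridian.

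\subsection{Line arrangements}
Let $M$ be the complement of a line arrangement in $\bC P^2$. The group $H_1(M)$ is generated by the meridians of the lines, the only relation being that their sum is zero.

\begin{proposition}\label{prop:kappa}
The map $\kappa:H_2(M)\to\ext H_1(M)$ is injective.
\end{proposition}

\begin{proof}
The group $H_2(M)$ has a basis of tori, and each member of the dual basis is a cup product of two classes of degree one; see \cite{orl-sol} and \cite[Sections 3.3 and 4.2]{sug}.
\end{proof}

We also use two theorems of Randell. The first says that the arrangements in a smooth family with constant intersection lattice are ambient isotopic \cite{ran-iso}. The second is the following presentation \cite{ran-pi}, \cite[Section 5.3]{orl-ter}. Consider a real affine arrangement without vertical lines. Its singular points cut the real lines into edges. The fundamental group of the complexified complement has one generator for each edge, and this generator is a meridian of the line. At a singular point of multiplicity $r$, let $x_1,\dots,x_r$ be the generators on the left, ordered by slope, and let $\bar x_1,\dots,\bar x_r$ be their continuations on the right. The defining relations are
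\begin{equation}\label{eq:randell}
[x_1\cdots x_r,\,x_j]=1,\qquad \bar x_j=(x_1\cdots x_{j-1})\,x_j\,(x_1\cdots x_{j-1})^{-1}.
\end{equation}
They imply
\begin{equation}\label{eq:randell2}
\bar x_j=(x_{j+1}\cdots x_r)^{-1}\,x_j\,(x_{j+1}\cdots x_r).
\end{equation}
In particular, $\bar x_1=x_1$ and $\bar x_r=x_r$.

\subsection{A loop of finite order}
The following statement is essentially due to Kashiwara \cite{kas}. A proof is given in Section \ref{sec:app}.

\begin{proposition}\label{prop:kas}
Let $m\in\{5,13,34,89,\dots\}$. There are a curve in $\bC P^2$ with complement $U_m$, a smooth closed curve $E\cong\bC$ in $U_m$, and a morphism $\eta=(w,v):U_m\to\bC^2$, all defined over $\bQ$, such that:
\begin{enumerate}[(1)]
\item $\eta$ restricts to an isomorphism $U_m\setminus E\to\bC^*\times\bC$;
\item $\eta(E)=\{(0,0)\}$, and $w$ vanishes to order $m$ along $E$.
\end{enumerate}
For $m=5$, one can take $U_5=\{f_3\neq0\}$, $w=f_2^5/f_3^2$ and $v=f_2\Theta/f_3$.
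\end{proposition}

For a curve $N\subset\bC^2$ which does not contain the origin, put
\[
X(N)=\eta^{-1}(\bC^2\setminus N),\qquad X^\circ(N)=X(N)\setminus E\cong(\bC^*\times\bC)\setminus N .
\]
Then $X(N)$ is the complement of a projective plane curve. Let $g$ be a meridian of $\{w=0\}$ close to the origin.

\begin{lemma}\label{lem:fill}
The group $\pi_1(X(N))$ is obtained from $\pi_1(X^\circ(N))$ by adding the relation $g^m=1$. The inclusion induces an isomorphism $H_2(X^\circ(N))\cong H_2(X(N))$.
\end{lemma}

\begin{proof}
The image under $\eta$ of a small meridian of $E$ stays close to the origin, and $w$ winds $m$ times along it. So this meridian is $g^m$. It has infinite order in $H_1(X^\circ(N))$, and $H_1(E)=0$. Now apply \eqref{eq:gysin}.
\end{proof}

\section{Second homotopy groups}\label{sec:pi2}
This section proves Theorem \ref{thm:affine}. Fix $i\geq0$, and put
\[
f=y^2-x^3,\qquad U=\{f\neq0\}\subset\bC^2,\qquad \Phi=\frac{x^{3i+1}y^{2i+1}}{f^{2i+1}}:U\to\bC .
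\]
Then $X_i=\bC^2\setminus D_i$ equals $U\setminus F$, where $F=\Phi^{-1}(1)$. The space $U$ is homotopy equivalent to the trefoil complement, so it is aspherical. Let $G=\pi_1(U)$.

\subsection{A model for the complement}
Let $\bC^*$ act on $U$ with weights $2$ and $3$. The function $\Phi$ has weight $-1$, and the orbit space of $U\setminus\{xy=0\}$ is identified with $\bC\setminus\{0,1\}$ by $\tau=y^2/f$. Hence
\[
(\tau,\Phi):U\setminus\{xy=0\}\to(\bC\setminus\{0,1\})\times\bC^*
\]
is an isomorphism, and $F\cong\bC\setminus\{0,1\}$. Let $a_0,b_0$ be a basis of $\pi_1(F)$ consisting of meridians of $\tau=0$ and $\tau=1$, and let $z$ be the loop given by the circle action.

\begin{lemma}\label{lem:gen}
We have $G=\langle a,b\mid a^2=b^3\rangle$, with $z=a^2$. The map $\pi_1(F)\to G$ is surjective, and it sends $a_0$ to $az^i$ and $b_0$ to $bz^i$.
\end{lemma}

\begin{proof}
Along a meridian of $\{y=0\}$, the function $\tau$ winds twice and $\Phi$ winds $2i+1$ times. Along a meridian of $\{x=0\}$, the function $\tau-1=x^3/f$ winds three times and $\Phi$ winds $3i+1$ times. Therefore
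\[
G=\langle a_0,b_0,z\mid z\text{ is central},\ a_0^2=z^{2i+1},\ b_0^3=z^{3i+1}\rangle .
\]
Put $a=a_0z^{-i}$ and $b=b_0z^{-i}$. Since $2i+1$ and $3i+1$ are coprime, $z$ lies in the subgroup generated by $a_0$ and $b_0$.
\end{proof}

Let $M_i=H_1(F;\bZ G)$ be the first homology of the $G$-cover of $F$.

\begin{proposition}\label{prop:model}
The space $X_i$ has Euler characteristic $1$ and fundamental group $\Pi=G\times\langle s\rangle$, where $\langle s\rangle\cong\bZ$. As a $\bZ\Pi$-module, $\pi_2(X_i)\cong M_i[s^{\pm1}]$.
\end{proposition}

\begin{proof}
Cover $X_i$ by the preimages under $\Phi$ of $\{\operatorname{Re}<1\}$ and of $\{\operatorname{Re}>0\}\setminus\{1\}$. Since $\Phi$ is a trivial bundle over $\bC^*$, these two sets and their intersection are homotopy equivalent to $U$, $F\times S^1$ and $F$, respectively. Thus
\[
X_i\simeq U\cup_F(F\times S^1).
\]
This gives $\chi(X_i)=1$ and, by Lemma \ref{lem:gen}, the fundamental group.

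Now use the Mayer--Vietoris sequence with coefficients in $\bZ\Pi$. The homology of $U$ vanishes in positive degrees. For $F\times S^1$ we have $H_2=0$ and $H_1=M_i$, with $s$ acting trivially. For $F$ we have $H_1=M_i[s^{\pm1}]$. So $\pi_2(X_i)=H_2(X_i;\bZ\Pi)$ is the kernel of the evaluation $M_i[s^{\pm1}]\to M_i$ at $s=1$. This kernel is $(s-1)M_i[s^{\pm1}]\cong M_i[s^{\pm1}]$.
\end{proof}

\subsection{The metabelian quotient}
Put $t=ab^{-1}$, $p=bt^{-2}$ and $q=tpt^{-1}$. The relation $a^2=b^3$ becomes $tqt^{-1}=p^{-1}q$. Thus $G=G'\rtimes\langle t\rangle$, where $G'$ is free on $p,q$, and conjugation by $t$ is the automorphism
\[
\sigma(p)=q,\qquad\sigma(q)=p^{-1}q .
\]
Moreover,
\[
z=(pt^2)^3=p\,\sigma^2(p)\,\sigma^4(p)\,t^6=\ell\,t^6,\qquad \ell=pq^{-1}p^{-1}q,
\]
and $\sigma(\ell)=\ell$ because $z$ is central. Since $a_0b_0^{-1}$ maps to $t$ and $b_0$ maps to $p\ell^it^{6i+2}$, some basis of $\pi_1(F)$ maps to $(t,p\ell^i)$.

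Let
\[
A=\bZ[G'/G'']=\bZ[p^{\pm1},q^{\pm1}],\qquad R=\bZ[G/G'']=\bigoplus_{k\in\bZ}At^k,
\]
and let $K$ be the field of fractions of $A$. We say that an element of $A$ has \textit{type $i$} if it is a unit multiple of $(i+1)-i\gamma$, where the monomial $\gamma$ belongs to a basis of $G'/G''\cong\bZ^2$. The elements of type $0$ are the units. An element of type $i\geq1$ is irreducible, and its coefficients determine $i$. Automorphisms of $G'/G''$ preserve the type.

\begin{proposition}\label{prop:ideal}
The module $R\otimes_{\bZ G}M_i$ is isomorphic to a left ideal $J_i\subset R$ with the following properties.
\begin{enumerate}[(1)]
\item $J_i$ contains an element $r_i=c_2t^2+c_1t+c_0$, where $c_0,c_1,c_2\in A$, and $c_0,c_2$ are coprime and of type $i$. This element generates $K\otimes_AJ_i$ over $K\otimes_AR$.
\item $J_i$ contains an element $\nu_i=t^{12}+d_1t^6+d_0$, where $d_1\in A$ and $d_0\in A^\times$.
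\end{enumerate}
\end{proposition}

\begin{proof}
The module $M_i$ is the kernel of
\[
(\bZ G)^2\to\bZ G,\qquad (u_1,u_2)\mapsto u_1(t-1)+u_2(p\ell^i-1),
\]
and the image of this map is the augmentation ideal. Identify $\bZ G/\bZ G(t-1)$ with $\bZ[G']$, on which $t$ acts by $\sigma$, and let $I\subset\bZ[G']$ be the augmentation ideal. Since $t-1$ is not a zero divisor, projection to $u_2$ gives an exact sequence
\[
0\to M_i\to\bZ G\to I\to0,\qquad 1\mapsto p\ell^i-1 .
\]
The module $I$ is free over $\bZ[G']$, with basis $p-1,q-1$. So the sequence remains exact after applying $A\otimes_{\bZ[G']}-$, which agrees with $R\otimes_{\bZ G}-$. Hence $R\otimes_{\bZ G}M_i$ is the annihilator $J_i$ of the class $\varepsilon$ of $p\ell^i-1$ in
\[
V=A\otimes_{\bZ[G']}I=Ae_1\oplus Ae_2 .
\]
Here $e_1,e_2$ are the classes of $p-1,q-1$, and $t$ acts $\sigma$-semilinearly by $te_1=e_2$ and $te_2=p^{-1}(e_2-e_1)$.

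By Fox calculus, the class of $\ell-1$ is
\[
e_0=(1-q^{-1})e_1+q^{-1}(1-p)e_2,
\]
and $te_0=e_0$. Thus $\varepsilon=e_1+ipe_0$ and $t\varepsilon=e_2+iqe_0$. We obtain
\begin{align*}
c_2&:=\det(\varepsilon,t\varepsilon)=(i+1)-ipq^{-1},\\
c_0&:=\det(t\varepsilon,t^2\varepsilon)=p^{-1}\sigma(c_2)=p^{-1}\bigl((i+1)-ip\bigr).
\end{align*}
These elements are coprime and of type $i$. With $c_1=-\det(\varepsilon,t^2\varepsilon)$, Cramer's rule gives $r_i\varepsilon=0$. Every element of $K\otimes_AR$ is congruent, modulo left multiples of $r_i$, to an element of $K+Kt$. As $\varepsilon$ and $t\varepsilon$ are independent over $K$, this proves (1).

Finally, $\sigma^6$ is the identity on $A$, so $t^6$ is an $A$-linear automorphism of $V$. Its characteristic polynomial gives $\nu_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
By Proposition \ref{prop:model}, it remains to show that $X_i\simeq X_j$ implies $i=j$. Put $H=\langle t,s\rangle\cong\bZ^2$ and
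\[
S=\bZ[\Pi/\Pi'']=\bigoplus_{h\in H}Ah,\qquad S_K=K\otimes_AS=\bigoplus_{h\in H}Kh .
\]
Then $S\otimes_{\bZ\Pi}\pi_2(X_i)$ is the left ideal $J_i[s^{\pm1}]$ of $S$, and it generates $S_Kr_i$ over $K$.

Fix a translation invariant total order on $H$, and write $\lc(u)\in K^\times$ for the leading coefficient of a non-zero $u\in S_K$. We have $\lc(u_1u_2)=\lc(u_1)\,\sigma^k(\lc(u_2))$ for some $k$, and similarly for the lowest coefficients. In particular, $S_K$ is a domain, and its units are the elements $ch$ with $c\in K^\times$ and $h\in H$.

A homotopy equivalence gives an automorphism $\psi$ of $\Pi$ and a $\psi$-semilinear bijection
\[
\Psi:J_i[s^{\pm1}]\to J_j[s^{\pm1}].
\]
The automorphism $\psi$ acts on $A$, $S$ and $S_K$, and permutes the summands $Kh$ by an automorphism of $H$. The map $\Psi$ extends to a bijection $S_Kr_i\to S_Kr_j$, so $\Psi(r_i)=ch\,r_j$ for a unit $ch$ of $S_K$. Since $\Psi(r_i)\in S$ and the coefficients of $r_j$ have no common factor, $c\in A$. The same argument for $\Psi^{-1}$ gives $c\in A^\times$.

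The supports of $r_j$, $\psi(r_i)$ and $\psi(\nu_i)$ lie on lines in $H$, so their leading terms occur at an end of the support. Hence $\lc(r_j)$ has type $j$, $\lc(\psi(r_i))$ has type $i$, and $\lc(\psi(\nu_i))$ is a unit. Write $\nu_i=\rho\,r_i$ with $\rho\in S_K$. The equation $\psi(\nu_i)=\psi(\rho)\psi(r_i)$ shows that $\lc(\psi(\rho))$ is the inverse of an element of type $i$. On the other hand,
\[
\Psi(\nu_i)=\psi(\rho)\,ch\,r_j
\]
lies in $S$, so its leading coefficient lies in $A$. Therefore an element of type $i$ divides an element of type $j$. If $i\geq1$, the two elements are associates, and $i=j$. By symmetry, the same holds if $j\geq1$.
\end{proof}

\section{Fundamental groups}\label{sec:pi1}
Fix $m$ as in Proposition \ref{prop:kas}, and fix $n\geq6$ with $\gcd(n-1,\varphi(m))=1$. Let $\xi$ be a primitive $m$-th root of unity. The curve $C_\xi$ will be obtained from a line arrangement with an action of $\mu_m$. We record the root of unity in a cycle of triple points; the use of cycles in the incidence graph for such a purpose is familiar from \cite{afg}.

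\subsection{The arrangement}
Take a projective plane with coordinates $(x:v:u)$, and let $\mu_m$ act by multiplication on $x$. The fixed locus consists of the point $O=(1:0:0)$ and the line $\Lambda=\{x=0\}$. Put $o=(0:0:1)$. Define linear forms in $(v,u)$ by
\begin{gather*}
\ell_1=u,\qquad \ell_2=v+u,\qquad \ell_3=2\ell_1+4\ell_2,\\
\ell_4=(1-c_1)\ell_1+c_1\ell_2,\quad
\ell_5=(1-c_2)\ell_2+c_2\ell_3,\quad
\ell_6=(1-c_3)\ell_3+c_3\xi\ell_1 .
\end{gather*}
Here $c_1,c_2,c_3$ are general rational numbers. Let $\ell_7,\dots,\ell_n$ be general rational forms. All these choices are independent of $\xi$. The arrangement $\cA_\xi$ consists of the lines
\[
V_j=\{\ell_j=0\}\quad(1\leq j\leq n)
\]
and
\[
L_{3k+j}=\{x=\xi^k\ell_j\},\quad K_{3k+j}=\{x=\xi^k\ell_{j+3}\}\quad(j=1,2,3,\ k\in\bZ/m).
\]
The indices of the lines $L_i$ and $K_i$ are taken in $\bZ/3m$, and $\xi\in\mu_m$ acts on them by $i\mapsto i+3$. The line $\Lambda$ is not a member of $\cA_\xi$, and no member contains $o$. We call a point \textit{multiple} if it lies on at least three lines.

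\begin{lemma}\label{lem:comb}
The multiple points of $\cA_\xi$ are the following.
\begin{enumerate}[(1)]
\item The point $O$, which lies on $V_1,\dots,V_n$.
\item The points $A_j=\Lambda\cap V_j$ for $1\leq j\leq6$. The point $A_j$ lies on $V_j$ and on the $m$ lines $\{x=\xi^k\ell_j\}$.
\item The triple points $P_i=L_i\cap L_{i+1}\cap K_i$ for $i\in\bZ/3m$.
\end{enumerate}
\end{lemma}

\begin{proof}
These incidences follow from the equations. Consider first the lines defined by $\ell_1,\ell_2,\ell_3$. At a further multiple point, either all three numbers $|\ell_1|,|\ell_2|,|\ell_3|$ would be equal and non-zero, or one would vanish and the other two would be equal and non-zero. The equation $\ell_3=2\ell_1+4\ell_2$ excludes both cases.

Now add the lines defined by $\ell_4,\ell_5,\ell_6$ in turn. As $c_j$ varies, $K_j$ moves in the pencil through $P_j$, and $V_{j+3}$ moves in the pencil through $O$. For all but finitely many $c_j$, these lines avoid the other singular points of the previous lines. By symmetry, so do the lines $K_{3k+j}$. The new lines meet one another only at $A_{j+3}$. Finally, $V_7,\dots,V_n$ are general lines through $O$.
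\end{proof}

Let $\cQ$ be the set of multiple points. Two distinct lines are \textit{adjacent} if they meet in a point of $\cQ$.

\begin{lemma}\label{lem:adj}
Let $Q$ be $O$ or one of the $P_i$. A line of $\cA_\xi$ not containing $Q$ is adjacent to at most one line through $Q$.
\end{lemma}

\begin{proof}
Each $L_i$ and each $K_i$ is adjacent to exactly one $V_j$, which settles the case $Q=O$. The three lines through $P_i$ pass through three different points $A_j$, so they are adjacent to different lines $V_j$. Their other neighbours not containing $P_i$ are as follows, with congruences modulo $3$:
\[
\begin{array}{ll}
\text{for }L_i: & L_{i-1},\ K_{i-1},\text{ and the }L_k\text{ with }k\equiv i;\\
\text{for }L_{i+1}: & L_{i+2},\ K_{i+1},\text{ and the }L_k\text{ with }k\equiv i+1;\\
\text{for }K_i: & \text{the }K_k\text{ with }k\equiv i.
\end{array}
\]
These three lists are disjoint.
\end{proof}

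\subsection{The group of the arrangement}
Let $M$ be the complement of $\cA_\xi$, and put $\Gamma=\pi_1(M,o)$. For $Q\in\cQ$, projection from $Q$ gives a map $p_Q:M\to S_Q$, where $S_Q$ is a sphere with one puncture for each line through $Q$. The group $F_Q=\pi_1(S_Q,p_Q(o))$ is a non-abelian free group. The map $\Gamma\to F_Q$ is surjective, and its kernel is normally generated by the meridians of the lines not containing $Q$.

Descriptions of the following kind are known for several classes of arrangements \cite{fan,egt,cfr}. We prove the one we need directly.

\begin{proposition}\label{prop:gamma}
The projections induce an isomorphism $\Gamma'\to\prod_{Q\in\cQ}F_Q'$. Consequently,
\[
\Gamma\cong\Bigl\{(h,(\gamma_Q))\in H_1(M)\times\prod_{Q\in\cQ}F_Q\ \Bigm|\ (p_Q)_*h=[\gamma_Q]\text{ for all }Q\Bigr\}.
\]
\end{proposition}

\begin{proof}
Regard $\Lambda$ as the line at infinity. The lines then form $n$ parallel classes, one for each $V_j$. An affine arrangement with the same incidences is determined by the $n$ slopes, the point $O$, and the intercepts of the lines $L_i$. The admissible parameters form a non-empty Zariski open subset of an affine space. This set is connected, and its real points are dense in the real parameter space. The statement depends only on $\Gamma$ and on the conjugacy classes of the meridians. By the isotopy theorem, we may therefore assume that the arrangement is real, and that the slope of $K_i$ lies between those of $L_i$ and $L_{i+1}$.

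We use the presentation \eqref{eq:randell} for $\Gamma_0=\pi_1(M\setminus\Lambda)$. Each $L_i$ has a single generator $l_i$. Each $K_i$ has two generators. By \eqref{eq:randell} and \eqref{eq:randell2}, they are conjugate by $l_i^{\pm1}$, and also by $l_{i+1}^{\pm1}$. Each $V_j$ has two generators, one on each side of $O$.

\textit{Step 1: all generators of two non-adjacent lines commute.}
Two such lines cross at a double point, where their generators commute. We first make an observation. Let $L$ be one of the lines $L_i,K_i$, and let $V_k$ be parallel to it. Suppose that an element commutes, for every $j\neq k$, with the generator of $V_j$ at the point $V_j\cap L$. Then it commutes with both generators of each $V_j$, $j\neq k$. Indeed, the lines $V_j$ of slope smaller than that of $L$ all cross $L$ on the same side of $O$. By \eqref{eq:randell} or \eqref{eq:randell2}, their left generators and their right generators generate the same subgroup. The same holds for the lines of larger slope.

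The claim is now clear for a pair $L_i,L_k$, and the observation gives it for a pair $L_i,V_j$. For a pair $L_i,K_k$, Lemma \ref{lem:adj} shows that $l_i$ commutes with $l_k$ or with $l_{k+1}$. Hence it commutes with both generators of $K_k$.

Next, let $L^*$ be a line $K_k$ or $V_j$ which is not adjacent to $K_i$. By Lemma \ref{lem:adj} and the cases already treated, the generators of $L^*$ commute with $l_i$ or with $l_{i+1}$. So the generator of $L^*$ at $L^*\cap K_i$ commutes with both generators of $K_i$. For $L^*=V_j$, we conclude by the observation. For $L^*=K_k$, we conclude by repeating the argument with $i$ and $k$ exchanged.

\textit{Step 2: the points $O$ and $P_i$.}
Let $Q$ be one of these points, with generators $x_1,\dots,x_r$, and put $\Gamma_Q=\langle x_1,\dots,x_r\rangle\subset\Gamma_0$. This subgroup contains all generators of the lines through $Q$. Since $x_1\cdots x_r$ is central in $\Gamma_Q$, we have $\Gamma_Q'=\langle x_j\mid j\neq k\rangle'$ for every $k$. By Step 1 and Lemma \ref{lem:adj}, the generators of all the other lines commute with $\Gamma_Q'$. Thus $\Gamma_Q'$ is normal in $\Gamma_0$.

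The map $\Gamma_Q\to F_Q$ is surjective, and it kills the central element $x_1\cdots x_r$. So $x_1,\dots,x_{r-1}$ map to a basis of $F_Q$, and $\Gamma_Q'$ maps isomorphically onto $F_Q'$. For any other $Q^*\in\cQ$, the image of $\Gamma_Q$ in $F_{Q^*}$ is cyclic, because at most one line contains both points. Let $\Gamma_1\subset\Gamma'$ be the image of the product of all the groups $\Gamma_Q'$. It follows that $\Gamma_1$ is normal in $\Gamma$, maps isomorphically onto $F_O'\times\prod_iF_{P_i}'$, and maps trivially to each $F_{A_j}$.

\textit{Step 3: the points $A_j$.}
Modulo the groups $\Gamma_Q'$, each line has a single generator, and the relations say exactly that non-parallel lines commute. This quotient of $\Gamma_0$ is $\prod_{j=1}^n\Phi_j$, where $\Phi_j$ is the free fundamental group of the affine complement of the $j$-th parallel class. A meridian of $\Lambda$ maps to an element $\beta=(\beta_1,\dots,\beta_n)$, where $\beta_j$ belongs to a basis of $\Phi_j$. The group $\Gamma/\Gamma_1$ is the quotient of $\prod_j\Phi_j$ by the normal closure $\langle\beta\rangle\prod_j[\beta_j,\Phi_j]$ of $\beta$. Since $\beta$ has infinite order in the abelianization,
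\[
\Gamma'/\Gamma_1\cong\prod_{j=1}^n\Phi_j'/[\beta_j,\Phi_j].
\]
For $j>6$ the group $\Phi_j$ is cyclic. For $j\leq6$ we have $\Phi_j/[\beta_j,\Phi_j]\cong\langle\beta_j\rangle\times F_{A_j}$. Hence $\Gamma'/\Gamma_1$ maps isomorphically onto $\prod_{j\leq6}F_{A_j}'$. Together with Step 2, this proves the first assertion. The second follows from it, since $\Gamma/\Gamma'=H_1(M)$.
\end{proof}

\subsection{The curves $C_\xi$}
Work in the chart $u=1$, which is the complement of $V_1$. The image of the arrangement under $(x,v)\mapsto(w,v)=(x^m,v)$ is the curve
\[
N_\xi=\Bigl\{\prod_{j=1}^{6}\bigl(w-\ell_j(v,1)^m\bigr)\prod_{j=2}^{n}\ell_j(v,1)=0\Bigr\},
\]
which does not contain the origin. We put $X_\xi=X(N_\xi)$, and we define $C_\xi$ by $X_\xi=\bC P^2\setminus C_\xi$. These curves are defined over $\bQ(\xi)$, and they are Galois conjugate.

Let $G_\xi=\pi_1(X_\xi)$. We have $X^\circ(N_\xi)=(M\setminus\Lambda)/\mu_m$. The loop $g$ lifts to a short arc near the fixed point $o$ and generates the deck group, while $g^m$ lifts to a meridian of $\Lambda$. So the normal closures of $g^m$ in $\pi_1(X^\circ(N_\xi))$ and in $\pi_1(M\setminus\Lambda)$ agree. By Lemma \ref{lem:fill},
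\begin{equation}\label{eq:semi}
G_\xi=\Gamma\rtimes\mu_m,
\end{equation}
where $\mu_m$ is generated by $g$ and acts through its action on $(M,o)$.

\begin{proposition}\label{prop:iso}
The isomorphism class of $G_\xi$ does not depend on $\xi$.
\end{proposition}

\begin{proof}
Let $\zeta$ be another primitive root, and match the lines of $\cA_\xi$ and $\cA_\zeta$ by their labels. This identifies the groups $H_1(M)$, and it identifies the action of $\xi$ on the first with that of $\zeta$ on the second. By Proposition \ref{prop:gamma} and \eqref{eq:semi}, it suffices to find isomorphisms between the corresponding groups $F_Q$ which match the homology classes of the punctures and intertwine these two actions.

Recall that every isomorphism between the abelianizations of two free groups of finite rank lifts to the groups. For $Q=O$, the action on $S_O$ is trivial, so any lift will do. The points $P_i$ are permuted freely, so we choose lifts for $P_1,P_2,P_3$ and extend them equivariantly. For $Q=A_j$, the coordinate $x/\ell_j$ identifies $S_Q$ with $\bC\setminus\mu_m$. The base point is $0$, and the action is by rotation. The loops $t_k$ which run along the segment from $0$ to $\xi^k$ and encircle $\xi^k$ form a basis, and $\xi$ sends $t_k$ to $t_{k+1}$. We match this basis with the corresponding basis for $\zeta$.
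\end{proof}

\subsection{Isomorphisms between the groups}
The isomorphism just constructed sends $\xi\in\mu_m$ to $\zeta$. We now show that, up to inversion, every isomorphism does so. For $Q\in\cQ$, put
\[
\cE_Q=p_Q^*H^1(S_Q;\bQ)\subset H^1(\Gamma;\bQ).
\]
This is the space of functions on the set of lines which are supported on the lines through $Q$ and have sum zero.

\begin{lemma}\label{lem:free}
Let $\Delta$ be a subgroup of finite index in $\Gamma$ which contains $\Gamma'$. The kernels $R_Q$ of the maps $\Delta\to F_Q$ are distinct. They are exactly the minimal members of the set of normal subgroups of $\Delta$ with non-abelian free quotient.
\end{lemma}

\begin{proof}
Each $\Delta/R_Q$ has finite index in $F_Q$, so it is a non-abelian free group. By Proposition \ref{prop:gamma}, we may regard $F_Q'$ as a normal subgroup of $\Delta$. It commutes with $R_Q$, and it is contained in $R_{Q^*}$ if and only if $Q^*\neq Q$. In particular, there are no inclusions among the groups $R_Q$.

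Let $\psi$ map $\Delta$ onto a non-abelian free group. Then $\psi(\Gamma')\neq1$, so $\psi(F_Q')\neq1$ for some $Q$. A non-trivial normal subgroup of a non-abelian free group has trivial centralizer. Hence $R_Q\subset\ker\psi$.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $f:G_\xi\to G_\zeta$ be an isomorphism. Then $f$ preserves the subgroups $\Gamma$ and the subspaces $\cE_O$. If the induced automorphism of $\mu_m$ is $\omega\mapsto\omega^c$, then $\xi^c=\zeta^{\pm1}$.
\end{proposition}

\begin{proof}
The subgroup of $G_\xi$ generated by all commutators and all $m$-th powers is characteristic and satisfies the hypothesis of Lemma \ref{lem:free}. So $f$ induces a bijection $f_\sharp$ between the two sets $\cQ$. Conjugation on the groups $R_Q$ is given by the action of $\mu_m=G_\xi/\Gamma$ on $\cQ$, which is faithful. Therefore $f$ preserves $\Gamma$, and
\begin{equation}\label{eq:equiv}
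f_\sharp(\omega Q)=\omega^cf_\sharp(Q)\qquad(\omega\in\mu_m).
\end{equation}
Applying Lemma \ref{lem:free} to $\Delta=\Gamma$, we see that $f^*$ maps $\cE_{f_\sharp(Q)}$ onto $\cE_Q$. The points $P_i$ are those not fixed by $\mu_m$. Among the fixed points, $O$ is the only one for which $\mu_m$ acts trivially on $\cE_Q$. Thus $f_\sharp$ preserves each of the three kinds of points in Lemma \ref{lem:comb}.

A relation $\sum_Qe_Q=0$ with $e_Q\in\cE_Q$ is the same as a $1$-cycle in the incidence graph of multiple points and lines. Consider the subgraph formed by one point $A_j$, three of the points $P_i$, and all the lines. A cycle in it must pass through $A_j$. The rest of the cycle is a path joining two different lines through $A_j$, and it visits consecutive points $P_i,\dots,P_{i+r-1}$ with $r\leq3$. The case $r=1$ is impossible. For $r\geq2$, the path joins $L_i$ or $K_i$ to $L_{i+r}$ or $K_{i+r-1}$. Two such lines pass through the same $A_j$ exactly when they are $L_i$ and $L_{i+3}$.

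Hence three points of the third kind are consecutive if and only if, for some $j$, the sum of their spaces $\cE_Q$ and $\cE_{A_j}$ is not direct. So $f_\sharp$ preserves consecutive triples. It also preserves consecutive pairs, which are the pairs lying in two consecutive triples. It follows that $f_\sharp(P_i)=P_{\pm i+e}$ for a fixed sign and a fixed $e$. Now $\xi$ acts on the first cycle by $i\mapsto i+3$, and $\zeta$ acts on the second in the same way. By \eqref{eq:equiv}, $\xi^c=\zeta^{\pm1}$.
\end{proof}

\section{Homotopy types and Zariski tuples}\label{sec:type}
In both remaining theorems, we find tori in the complement and apply Lemma \ref{lem:det}.

\subsection{An abelian fundamental group}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
Take $m=5$ and $N_a=\{(v-1)(wv^a-1)=0\}$. By Proposition \ref{prop:kas}, the complement of the curve in the theorem is $Y_a=X(N_a)$.

The functions $v$ and $wv^a$ identify $Z=X^\circ(N_a)\setminus\{v=0\}$ with $(\bC\setminus\{0,1\})^2$. Let $s_0,s_1$ be meridians of $0,1$ in the first factor, and let $t_0,t_1$ be those in the second, so that
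\[
\pi_1(Z)=\langle s_0,s_1\rangle\times\langle t_0,t_1\rangle .
\]
The removed curve $\{v=0\}\cong\bC^*$ has meridian $s_0t_0^a$, and $g=t_0$. By Lemma \ref{lem:fill}, the group $\pi_1(Y_a)$ is obtained by imposing $s_0=g^{-a}$ and $g^5=1$. Since $a$ is prime to $5$, the elements $s_0$ and $g$ then generate the same subgroup. So $\pi_1(Y_a)\cong\bZ/5\times\bZ^2$, with generators $g,s_1,t_1$. Moreover,
\[
\chi(Y_a)=\chi(Z)+\chi(\bC^*)+\chi(E)=2 .
\]

The group $H_2(Z)$ is free on the four tori $s_i\times t_j$. The torus of meridians over a generator of $H_1(\{v=0\})$ is $\pm s_0\times t_0$, and the meridian $s_0t_0^a$ has infinite order in $H_1(Z)$. By \eqref{eq:gysin} and Lemma \ref{lem:fill}, the other three tori form a basis of $H_2(Y_a)$. Their images under $\kappa$ are
\[
\kappa(s_1\times t_0)=-g\wedge s_1,\qquad
\kappa(s_0\times t_1)=-a\,g\wedge t_1,\qquad
\kappa(s_1\times t_1)=s_1\wedge t_1 .
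\]
Let $T=\kappa^{-1}(g\wedge H_1(Y_a))$, which is spanned by the first two tori, and let $W=H_1(Y_a)/\Tors$. This is a marking of rank $2$ with $\delta(Y_a)=\pm a$, and every homotopy equivalence respects it. If $Y_1\simeq Y_2$, then Lemma \ref{lem:det} gives $2\equiv\pm c^2\pmod5$ for some $c$. This is impossible.
\end{proof}

\subsection{Galois conjugate curves}
We return to the notation of Section \ref{sec:pi1}. By \eqref{eq:semi}, the group $H_1(X_\xi)$ is the direct sum of $\mu_m$ and the coinvariants of $H_1(M)$. The coinvariants are generated by the orbits of lines, with one relation in which $V_1$ has coefficient $1$, so they are free. Thus $\Tors H_1(X_\xi)$ is generated by $g$, and it maps isomorphically onto $G_\xi/\Gamma$.

The function $v$ maps $X_\xi$ to $S_O$ and induces a surjection
\[
\varpi:H_1(X_\xi)\to W=H_1(S_O)\cong\bZ^{n-1}.
\]
Its kernel is the annihilator of $\cE_O\subset H^1(\Gamma;\bQ)^{\mu_m}=H^1(X_\xi;\bQ)$. Let $\widetilde X_\xi\to X_\xi$ be the $m$-fold cover with group $\Gamma$, and let $\tr$ be its transfer. We define
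\[
T=\{\tau\in H_2(X_\xi)\mid\kappa(\tr\tau)=0\text{ in }\ext H_1(\widetilde X_\xi)\}.
\]
These are the classes whose transfer is not detected by cup products of degree one classes.

\begin{proposition}\label{prop:mark}
The pair $(T,\varpi)$ is a marking of rank $n-1$, and $\delta(X_\xi)=\pm1$.
\end{proposition}

\begin{proof}
The projection $p_O$ identifies $\Lambda\cap M$ with $S_O$. Choose loops $\gamma_1,\dots,\gamma_{n-1}$ in $\Lambda\cap M$ which form a basis of its first homology. For small $\epsilon>0$, consider the tori
\[
\tilde\tau_i=\{|x|=\epsilon\}\times\gamma_i\subset M\setminus\Lambda,\qquad
\tau_i=\{|w|=\epsilon^m\}\times\gamma_i\subset X^\circ(N_\xi).
\]
The classes $\tau_i$ are independent, since they map to a basis of $H_2(\bC^*\times S_O)$.

By Lemma \ref{lem:fill}, we can identify $H_2(X_\xi)$ with $H_2(X^\circ(N_\xi))$. This group is torsion-free, because $X^\circ(N_\xi)$ is a smooth affine surface. Over $X^\circ(N_\xi)$, the cover restricts to $M\setminus\Lambda$, and $\kappa\circ\tr$ is the composite
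\[
H_2(X^\circ(N_\xi))\xrightarrow{\ \tr\ }H_2(M\setminus\Lambda)\longrightarrow H_2(M)\xrightarrow{\ \kappa\ }\ext H_1(M).
\]
The last map is injective by Proposition \ref{prop:kappa}. By \eqref{eq:gysin}, the kernel of the middle map is spanned by the classes $\tilde\tau_i=\tr\tau_i$. The first map is injective, since the transfer followed by the projection is multiplication by $m$. Hence $\tau_1,\dots,\tau_{n-1}$ is a basis of $T$.

The two circles of $\tau_i$ are homologous to $g$ and to a push-off of $\gamma_i$. So $\kappa(\tau_i)\in g\wedge H_1(X_\xi)$ and $\lambda(\tau_i)=[\gamma_i]$. The classes $[\gamma_i]$ form a basis of $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zariski}]
Part (1) is Proposition \ref{prop:iso}. Complex conjugation is a homeomorphism from $X_\xi$ to $X_{\xi^{-1}}$, which gives one direction of (2).

Conversely, let $f:X_\xi\to X_\zeta$ be a homotopy equivalence, and write $f_*g=cg$ in homology. Then $f$ induces $\omega\mapsto\omega^c$ on $\mu_m$, and Proposition \ref{prop:rigid} gives
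\[
\xi^c=\zeta^{\pm1}.
\]
By the same proposition, $f$ preserves $\ker\varpi$ and lifts to the $m$-fold covers. So it commutes with the transfers and preserves $T$. Lemma \ref{lem:det} and Proposition \ref{prop:mark} now give $c^{n-1}\equiv\pm1\pmod m$. The number $n-1$ is prime to the even number $\varphi(m)$, so $c\equiv\pm1\pmod m$. Therefore $\zeta=\xi^{\pm1}$.
\end{proof}

\section{Appendix: Kashiwara's curves}\label{sec:app}
Here we prove Proposition \ref{prop:kas}. The curves and the recursion which defines them come from \cite{kas}. Let $\Theta=xyz-x^3-y^3$, and define
\begin{gather*}
d_0=d_1=1,\qquad d_{s+1}=3d_s-d_{s-1},\\
f_0=x,\qquad f_1=y,\qquad f_{s-1}f_{s+1}=f_s^3+\Theta^{d_s}.
\end{gather*}
The numbers $d_2,d_3,d_4,\ldots=2,5,13,\dots$ are Fibonacci numbers of odd index. By the recursion, each $d_s$ is prime to $3$ and to $d_{s-1}$. The functions $f_2$ and $f_3$ are those of the introduction.

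\begin{lemma}\label{lem:poly}
Each $f_s$ is a homogeneous polynomial of degree $d_s$ which is prime to $\Theta$ and, for $s\geq1$, to $f_{s-1}$. Moreover,
\begin{equation}\label{eq:jac}
df_{s-1}\wedge df_s\wedge d\Theta=\pm f_{s-1}f_s\,dx\wedge dy\wedge dz .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion is clear for $f_0,f_1,f_2$. Assume it up to $f_{s+1}$. Modulo $f_s$, we have $f_{s-1}f_{s+1}\equiv\Theta^{d_s}$ and $f_{s-1}^3\equiv-\Theta^{d_{s-1}}$. The second congruence is the previous step of the recursion if $s\geq2$, and is immediate if $s=1$. Hence
\[
f_{s-1}^3\bigl(f_{s+1}^3+\Theta^{d_{s+1}}\bigr)\equiv\Theta^{3d_s}-\Theta^{d_{s-1}+d_{s+1}}=0\pmod{f_s},
\]
and $f_{s+2}$ is a polynomial. The cubic $\Theta$ is irreducible and $f_sf_{s+2}\equiv f_{s+1}^3\pmod\Theta$, so $\Theta$ does not divide $f_{s+2}$. A common factor of $f_{s+1}$ and $f_{s+2}$ would divide a power of $\Theta$, so there is none.

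Equation \eqref{eq:jac} is clear for $s=1$. To pass from $s$ to $s+1$, differentiate the recursion and multiply by $df_s\wedge d\Theta$.
\end{proof}

\begin{lemma}\label{lem:cover}
For $s\geq1$, the map $\Psi=(f_{s-1},f_s,f_{s+1},\Theta)$ is an isomorphism from $\{f_s\neq0\}\subset\bC^3$ onto the smooth variety
\[
Y=\{(a,b,c,\theta)\in\bC^4\mid ac=b^3+\theta^{d_s},\ b\neq0\}.
\]
\end{lemma}

\begin{proof}
We prove by induction both the lemma and the statement that $(f_{s-1},f_s,\Theta)$ maps $\{f_{s-1}f_s\neq0\}$ isomorphically onto $\bC^*\times\bC^*\times\bC$. This statement is clear for $s=1$. Assume it for $s$. Then $\Psi$ is an isomorphism over $\{a\neq0\}$.

The form $da\wedge db\wedge d\theta/(ab)$ is regular and nowhere zero on $Y$. By \eqref{eq:jac}, it pulls back to $\pm dx\wedge dy\wedge dz$. So $\Psi$ is \'etale and birational, hence an open immersion. Its image is affine, so the complement of the image has pure codimension one, and this complement lies in $\{a=0\}$. The divisor $\{a=0\}$ is irreducible because $\gcd(3,d_s)=1$. It meets the image because $f_{s-1}$ is prime to $f_s$. Hence $\Psi$ is surjective. Restricting to $\{c\neq0\}$ gives the statement for $s+1$.
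\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kas}]
Let $m=d_s$, and put $U_m=\bC P^2\setminus\{f_s=0\}$. This surface is the quotient of $\{f_s=1\}\subset\bC^3$ by the free scalar action of $\mu_m$. By Lemma \ref{lem:cover},
\[
U_m\cong\{(a,c,\theta)\in\bC^3\mid ac=1+\theta^m\}/\mu_m,
\]
where the weights are $d_{s-1}$, $d_{s+1}$ and $3$. Choose $e\geq1$ with $ed_{s-1}+3\equiv0\pmod m$, and define the invariant functions
\[
w=a^m,\qquad v=a^e\theta .
\]
The set $\{a\neq0\}$ is $\bC^*\times\bC$ with coordinates $(a,v)$, and $\mu_m$ acts faithfully on $a$. So $(w,v)$ identifies its quotient with $\bC^*\times\bC$. The divisor $\{a=0\}$ is reduced and consists of the $m$ disjoint lines $\theta^m=-1$, which are permuted transitively. Its quotient is a curve $E\cong\bC$ on which $v$ vanishes and along which $w$ has order $m$. For $m=5$ we can take $e=1$, which gives the stated formulas.
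\end{proof}

\end{document}
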